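# No incongruent states in the two-dimensional Edwards–Anderson spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in the Edwards–Anderson model on $\mathbb Z^2$, almost surely, any two Gibbs states have asymptotically the same bond correlations outside a set of density zero. The statement is uniform over all boundary conditions, including those chosen after seeing the couplings. It holds at every positive temperature for every symmetric coupling law of finite variance, including $\pm J$ and diluted laws. It also holds for ground states with, for example, Gaussian couplings. The proof uses the invariance of the disorder under the insertion of frustrated plaquettes.

## 1. Results

The Hamiltonian is $-\sum_e J_e\eta_e$, where $\eta_e=\sigma_x\sigma_y$ for an edge $e=xy$ of $\mathbb Z^2$. The $J_e$ are i.i.d. with law $\nu$. The bond variables $\eta$ determine $\sigma$ up to a global flip, and we usually regard Gibbs measures as laws of $\eta$. At $\beta=\infty$, a Gibbs measure means a law on ground states, that is, on configurations whose energy no finite flip can lower.

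**Standing assumption.** The law $\nu$ is symmetric and has finite nonzero variance. Either $0<\beta<\infty$, or $\beta=\infty$ and $\nu$ is nonatomic with an interval as its support.

Write $\langle\cdot\rangle^\tau_L$ for the Gibbs measure in $B_L=[-L,L]^2$ with spins $\tau$ outside, and $O_z$ for the translate of a function $O$ by $z$.

**Theorem 1.** There is a measurable, translation-covariant family of Gibbs measures $\mu_J$ such that, almost surely, for every local function $O$ of $\eta$,
$$
\lim_{L\to\infty}\ \max_\tau\ \frac1{|B_L|}\sum_{z\in B_L}\big|\langle O_z\rangle_L^\tau-\mu_J(O_z)\big|=0. \tag{1}
$$
At $\beta=\infty$, $\mu_J$ is a single ground state pair.

**Corollary 2.**

1. Almost surely, for any two Gibbs states and any $\varepsilon>0$, the edges at which their expectations of $\eta_e$ differ by more than $\varepsilon$ have density zero. At $\beta=\infty$, the domain walls between any two ground states have density zero.
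2. Every random Gibbs state whose joint law with $J$ is translation invariant has bond law $\mu_J$. As a measure on spins, it is a mixture of one pure state and its global flip.
3. With periodic boundary conditions, $\langle O\rangle\to\mu_J(O)$ in probability, without passing to a subsequence.
4. The difference between the periodic and antiperiodic free energies on the torus of side $L$ has variance $o(L)$.

### Previous work

States that differ on a positive density of bonds are called *incongruent*. Fisher and Huse [9] argued that they do not exist. The known results are as follows.

- The Aizenman–Wehr method [1] shows in two dimensions that *signed* spatial averages are insensitive to boundary conditions. Dario, Harel and Peled [6] made this quantitative and conjectured pointwise uniqueness.
- Newman and Stein [11] proved that two ground states drawn from a metastate differ by at most one domain wall. Arguin, Damron, Newman and Stein [2] proved metastate uniqueness in the half-plane.
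- Arguin, Newman, Stein and Wehr [3, 4] excluded countable families of states with unequal weights in the plane. They left equal weights and uncountable families open.
- The strongest previous statement is in recent work of Newman and Stein [13]. For continuous couplings, the zero-temperature translation-covariant metastate generated by coupling-independent boundary conditions is unique and supported on one pair. Their positive-temperature results, also for continuous couplings, are in [12].

### What is new

Theorem 1 applies to all states and all boundary conditions simultaneously, with the absolute value inside the average. At positive temperature it needs no continuity of $\nu$. For the $\pm J$ model, even part 3 of the corollary is new, as far as I know.

The proof does not use [12, 13]. The main work is in Propositions 7, 9 and 10. Proposition 9 also gives an independent proof of the metastate statement of [13] under our assumptions. The passage from metastates to arbitrary boundary conditions uses a perturbation idea from [1].

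I do not exclude additional ground states with domain walls of density zero, so the full uniqueness conjecture remains open. Nor do I exclude breaking of the global spin-flip symmetry at positive temperature.

### Idea of the proof

Two incongruent states would differ along a single wall of positive density. Let $h$ be the energy difference accumulated along it. Sign symmetry bounds the increments of $h$ by the square root of the distance in the plane. This corresponds to $n^{1/4}$ after $n$ steps along the wall. On the other hand, inserting a frustrated plaquette on the wall can reverse the increments of $h$ on one half of it without moving the wall. This forces almost diffusive growth of $h$, a contradiction.

## 2. Preliminaries

We use two standard facts.

- **Burton–Keane** [5; 10, Ch. 7]. In a translation-invariant bond percolation on $\mathbb Z^2$, every cluster has at most two ends. If the percolation is insertion tolerant, there is at most one infinite cluster.
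- **Erdős–Littlewood–Offord** [8]. If at least $m$ terms of a sum with independent fair signs have modulus at least $b$, then the sum lies in a given interval of length $\lambda b$ with probability at most $C(1+\lambda)/\sqrt m$.

### The dual picture

From now on, vertices and paths belong to the dual lattice unless stated otherwise, and each edge is identified with its dual. Sets are added modulo 2. We write $uv$ for $\{u\}+\{v\}$, and similarly for more points. For an edge set $\gamma$, let $\partial\gamma$ be its set of vertices of odd degree.

Write $J_e=s_ea_e$, where $a_e=|J_e|$ and $s_e$ is an independent fair sign. We keep $s_e$ as part of $J$ even if $a_e=0$. Let $T=\partial\{e:s_e=-1\}$ be the set of frustrated plaquettes. A configuration is encoded by its set of unsatisfied edges, $F=\{e:s_e\eta_e=-1\}$. The only constraint is $\partial F=T$. Up to a constant, the energy is $2a(F)=2\sum_{e\in F}a_e$.

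### Metastates

Let $\Lambda_n$ be the edge set of $B_n$. A *system of order $n$* is a spin system on a larger square, with free boundary conditions and Hamiltonian
$$-\sum_{e\in\Lambda_n}J_e\eta_e+H'.$$
Here $H'$ depends only on the bond variables off $\Lambda_n$, and $(H',J_{\Lambda_n^c})$ is independent of $J_{\Lambda_n}$. At $\beta=\infty$ we also require that $H'$ is a nearest-neighbour Ising Hamiltonian, and that almost surely no nontrivial signed sum of the couplings vanishes.

For $\beta<\infty$, the *state* of the system is its Gibbs measure $\mu$. For $\beta=\infty$, it is the function
$$c(S,b)=\min_{\partial F=T+S}(a+b)(F)-\min_{\partial F=T}a(F),$$
where $S$ is a finite even vertex set and $b$ has finite support. The minima are taken in the finite dual graph, with the weights and frustrated plaquettes of the system. This is a version of the excitation metastate of [11, 4].

A *metastate* is a translation-invariant limit in law of $(J,\text{state})$ along systems of orders tending to infinity. A mixture of two metastates is a metastate.

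Changing finitely many couplings transforms the state by a continuous rule: one reweights $\mu$, or shifts the arguments of $c$ and subtracts a constant. Whenever we change couplings, we transform the state by this rule. Independence passes to weak limits, so metastates satisfy:

> **Covariance.** For finite $\Lambda$, $J_\Lambda$ is independent of $J_{\Lambda^c}$ together with the state obtained by resetting $J_\Lambda$ to fixed values.

In particular, reversing the signs on a fixed finite set preserves the law. A *pair* consists of two metastates over the same $J$ that are jointly translation invariant and jointly covariant. Conditionally independent metastates form a pair.

At $\beta=\infty$, the function $t\mapsto c(S,t\mathbf 1_e)$ has the form $\min(\alpha,\alpha'+t)$. Covariance and nonatomicity give $\alpha\ne\alpha'$ almost surely. Hence minimizers, and also $o(1)$-minimizers, converge locally to a configuration $F^S$ determined by $c$. Put
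$$F=F^\varnothing,\qquad d(S)=c(S,0),\qquad w_e=J_e\eta_e,$$
where $\eta$ corresponds to $F$. The following facts pass to the limit from finite systems.

- **(G1)** For finite $\gamma$, $d(\partial\gamma)\le w(\gamma)$ and $|d(S+\partial\gamma)-d(S)|\le a(\gamma)$.
- **(G2)** Vary $a_e$ without changing whether $e\in F$. Then $F$ is unchanged, and $d(S)$ is a concave function of $w_e$. Its slope is $1$ when $e\in F+F^S$ and $0$ otherwise.

For $\beta<\infty$, define
$$\ell(\partial\gamma)=\log\mu\Big(\exp\Big(-2\beta\sum_{e\in\gamma}J_e\eta_e\Big)\Big).$$
By the Gibbs property, this depends only on $\partial\gamma$. Reversing the signs on $\gamma$ replaces $\ell(S)$ by $\ell(S+\partial\gamma)-\ell(\partial\gamma)$, and likewise for $d$.

**Lemma 3.** $\mathbb E\,d(uv)^2\le C|u-v|_1$ and $\mathbb E\,\ell(uv)^2\le C|u-v|_1$.

*Proof.* Take a shortest path from $u$ to $v$, and use covariance to condition on everything except its signs. Reversing all these signs negates the variable, so its conditional mean is zero. Reversing the sign at $e$ changes it by at most $Ca_e$. Apply the Efron–Stein inequality. ∎

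An *invariant Gibbs law* is a translation-invariant law of $(J,\eta)$ with the given marginal for $J$, whose conditional law given $J$ is Gibbs.

**Lemma 4** (after [1]). Let $G(J,\eta)$ be bounded, continuous and local. If $\beta=\infty$, assume $G=g(J)\eta_e$. There is a metastate whose sample satisfies $\mathbb EG\ge\mathbb E^*G$ for every invariant Gibbs law $\mathbb P^*$.

*Proof.* In $B_m$ with free boundary conditions, subtract $\delta\sum_zG_z$ from the Hamiltonian, summing over the translates supported in $B_m$. Let $\Phi(\delta)$ be $\beta^{-1}\log Z$, or minus the ground state energy if $\beta=\infty$. Convexity, followed by decoupling of the boundary and Jensen's inequality, gives
$$\delta\,\mathbb E\Big\langle\sum_zG_z\Big\rangle_\delta\ \ge\ \mathbb E[\Phi(\delta)-\Phi(0)]\ \ge\ \delta\sum_z\mathbb E^*G_z-Cm .$$

Take $\delta=m^{-1/2}$ and $n=\lfloor m^{1/5}\rfloor$. Recentre at a uniform point at distance at least $2n$ from the boundary. Delete the perturbation terms that involve couplings or bonds of $\Lambda_n$. At $\beta=\infty$, also add negligible independent continuous noise to the couplings off $\Lambda_n$.

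This gives a system of order $n$, and it changes the Hamiltonian by $O(\delta n^2)=o(1)$. Any subsequential limit is therefore translation invariant and has the required property. ∎

### Two ergodic lemmas

Let $\theta$ be an invertible probability-preserving map with invariant $\sigma$-field $\mathcal I$.

**Lemma 5** (cf. Eagleson [7]). Suppose $\Phi_n$ is uniformly bounded and $\Phi_n\circ\theta-\Phi_n\to0$ in probability. Then for every $\psi\in L^1$,
$$\mathbb E[\psi\Phi_n]-\mathbb E\big[\mathbb E(\psi|\mathcal I)\,\Phi_n\big]\to0.$$

*Proof.* This is immediate when $\psi$ is invariant or has the form $f-f\circ\theta$. Such functions span a dense subspace of $L^1$. ∎

**Lemma 6.** Let $(h_i)_{i\in\mathbb Z}$ have stationary increments and $h_0=0$. Almost surely, $\frac1n\sum_{i=1}^n\delta_{h_i}$ and $\frac1n\sum_{i=1}^n\delta_{h_{-i}}$ converge vaguely to the same sub-probability measure $\mathcal L$.

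*Proof.* The map $(\omega,t)\mapsto(\theta\omega,t+h_1)$ preserves the product of the probability measure with Lebesgue measure. For $f\in C_c(\mathbb R)$, the forward and backward Birkhoff averages of $f(t)$ converge almost everywhere. Both limits equal the $L^2$ projection onto invariant functions. Uniform continuity extends this from almost every $t$ to every $t$. Now use a countable dense family of functions $f$. ∎

We will use repeatedly that a finite measure invariant under a nonzero translation is zero.

## 3. A line that cannot exist

A *marked line* is a translation-invariant random object that is either empty or a two-sided sequence $(u_i)$ of distinct vertices with real marks $h_i=h(u_i)$. Indices are defined up to a shift, and marks up to an additive constant.

Suppose the origin lies on the line with probability $\rho>0$. Let $\mathbf P$ be the law conditioned on this event, normalized by $u_0=0$ and $h_0=0$. By mass transport, moving the root to $u_1$ preserves $\mathbf P$.

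**Proposition 7.** No marked line with $\rho>0$ has all three of the following properties.

- **(A)** As $M\to\infty$,
$$\delta(M):=\sup_{u,v}\mathbb P\big(u,v\text{ lie on the line},\ |h(u)-h(v)|>M|u-v|_1^{1/2}\big)\to0.$$
- **(B)** $\mathcal L=0$ almost surely.
- **(C)** There is a coupling of two rooted lines $(u,h)$ and $(u,\tilde h)$ with the same vertices, each with law absolutely continuous with respect to $\mathbf P$, such that $\tilde h_i=h_i$ for $i\ge0$ and the family $(\tilde h_i+h_i)_{i<0}$ is tight.

*Proof.* Suppose all three hold. Symmetrize the coupling, so that both marginals equal $\psi\mathbf P$. The law $\mathbf Q=\mathbf E(\psi|\mathcal I)\,\mathbf P$ is stationary along the line.

**Step 1: slow growth.** We show that
$$\sup_{0\le i\le n}\mathbf Q(|h_i|>n^{0.3})\to0. \tag{2}$$

Fix $\varepsilon>0$ and put $L=\lceil\sqrt{n/\varepsilon}\,\rceil$. Call a point $u$ of the line in an $L\times L$ box

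- *late* if fewer than $\varepsilon L^2$ points of the line in the box come more than $n$ steps after it;
- *irregular* if at least $\varepsilon L^2/2$ points $v$ of the line in the box satisfy $|h(v)-h(u)|>M\sqrt{2L}$.

A fixed box has at most $3\varepsilon L^2$ late points. By (A), it has at most $2\delta(M)L^2/\varepsilon$ irregular points on average.

For $1\le i\le n$, choose a uniform box containing $u_{-i}$. The $\mathbf P$-probability that $u_{-i}$ is late or irregular is at most $(3\varepsilon+2\delta(M)/\varepsilon)/\rho$. Take $\varepsilon$ small and then $M$ large. By absolute continuity, with probability close to one in the coupling, $u_{-i}$ is not late and is regular for both $h$ and $\tilde h$. Then some $j>0$ satisfies
$$|h_j-h_{-i}|\le M\sqrt{2L},\qquad|\tilde h_j-\tilde h_{-i}|\le M\sqrt{2L}.$$
Since $h_j=\tilde h_j$ and $h_{-i}+\tilde h_{-i}$ is tight, $h_{-i}/n^{1/4}$ is tight under $\psi\mathbf P$, uniformly in $i\le n$. Lemma 5, applied to $\min(1,|h_{-i}|/n^{0.3})$, and stationarity give (2).

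**Step 2: random signs.** Fix a large integer $k$. Divide $I=[0,kn)$ into consecutive blocks $I_1,\dots,I_k$ of length $n$. Independently of $h$, make the following uniform choices:

- two block indices $r,s$;
- times $i\in I_r$ and $j\in I_s$;
- two further times $i_p,i_p'\in I_p$ for each $p$.

Put $Z=|h_i-h_j|$ and $Y_p=|h_{i_p}-h_{i_p'}|$. When $|r-s|>k^{0.95}$, let $Y^*$ be the $\lceil k^{0.88}\rceil$-th largest $Y_p$ with $p$ strictly between $r$ and $s$. We claim that
$$\limsup_{n\to\infty}\mathbf Q\big(|r-s|>k^{0.95},\ Z\le k^{0.42}Y^*\big)\le Ck^{-0.02}. \tag{3}$$

Let $\Phi=\varphi(Z/(k^{0.42}Y^*))$, where $\varphi$ is Lipschitz with values in $[0,1]$, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. By (B), $Y^*\to\infty$ in probability. So tight perturbations of the finitely many sampled values of $h$ change $\Phi$ by $o(1)$ in probability. This covers a shift of all times by one step, and also the errors in (C).

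Condition on the sampled times and translate one of them to $0$. Lemma 5 lets us replace $\mathbf Q$ by $\psi\mathbf P$. We then exchange $h$ with $\tilde h$, and use Lemma 5 again to return to $\mathbf Q$. It follows that reversing all increments to the left of a sampled time changes the expectation of $\Phi$ by $o(1)$.

Reversals at the times $i_p,i_p'$ preserve every $Y_p$, so this argument can be repeated $2k$ times. We may therefore give the increments $h_{i_p}-h_{i_p'}$ independent fair signs, at a cost $o(1)$. The Erdős–Littlewood–Offord bound now gives (3).

**Step 3: choosing a scale.** For measures on $\mathbb R$, use the positive definite form
$$\langle m,m'\rangle_t=\iint \exp(-e^{-t}|x-y|)\,m(dx)\,m'(dy).$$
For probability measures it lies in $[0,1]$ and is nondecreasing in $t$. Let $m_r$ and $m_I$ be the empirical laws of $h$ on $I_r$ and $I$.

Let $N$ be a large multiple of $10$, and put $t^*=0.31N\log k$. Since $m_I$ is the average of the $m_r$,
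$$G(n):=\mathbf E_{\mathbf Q}\int_0^{t^*}\frac1k\sum_r\|m_r-m_I\|_t^2\,dt=\mathbf E_{\mathbf Q}\int_0^{t^*}\big(\|m_1\|_t^2-\|m_I\|_t^2\big)\,dt.$$
The sum $\sum_{l<N}G(k^l)$ telescopes and is at most $t^*$. So some $n=k^l$ with $N/10\le l<N$ satisfies
$$G(n)\le0.35\log k. \tag{4}$$

Now let $k\to\infty$, with $N=N(k)$ so large that all errors that vanish as $n\to\infty$ are $o(1)$. The abbreviation "w.h.p." refers to this limit.

Define $\alpha_r<\alpha_r'$ by $\|m_r\|_{\alpha_r}=0.98$ and $\|m_r\|_{\alpha'_r}=0.99$. By (B) and (2), w.h.p. all these numbers exist and lie in $(0,0.305\log n)$. We work on this event. On it, $\alpha_r+0.4\log k\le t^*$ for every $r$.

**Step 4: most blocks have many comparable neighbours.** For $\alpha'_s<t<\alpha_r$ we have $\|m_r-m_s\|_t\ge0.01$. So (4) and Markov's inequality give, w.h.p.,
$$k^{-2}\sum_{r,s}(\alpha_r-\alpha_s')_+\le\log^2k.$$

Let $b$ be the $\lceil k/\log k\rceil$-th smallest $\alpha'_s$. Then $k^{-1}\sum_r(\alpha_r-b)_+\le\log^3k$. Hence $[\alpha_r,\alpha_r']$ meets $[b,b+\log^4k]$ for all but $o(k)$ indices $r$. Classify these indices by the integer part of a point in the intersection. There are $O(\log^4k)$ classes.

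Divide $\{1,\dots,k\}$ into windows of length $\lfloor k^{0.95}\rfloor$. In each window, discard the first and last $\lceil k^{0.9}\rceil$ members of each class. This discards $o(k)$ indices. Each remaining $r$ has, on each side and within distance $k^{0.95}$, at least $k^{0.9}$ indices $p$ with $\alpha'_p\ge\alpha_r-1$.

For such $p$ we have $\|m_p\|_{\alpha_r-1}\le0.99$. So, given $h$, the event $Y_p\ge c_0e^{\alpha_r}$ has probability at least $c_0$, for an absolute constant $c_0>0$. The $Y_p$ are conditionally independent. Therefore $Y^*\ge c_0e^{\alpha_r}$ w.h.p.

**Step 5: contradiction.** By (3), w.h.p. $Z\ge c_0k^{0.42}e^{\alpha_r}$. Hence $\langle m_r,m_I\rangle_{\alpha_r+0.4\log k}\to0$ in probability. Throughout the interval $\alpha_r\le t\le\alpha_r+0.4\log k$, we then have w.h.p.
$$\|m_r-m_I\|_t^2\ge\|m_r\|_t^2-2\langle m_r,m_I\rangle_t\ge0.96-o(1).$$
Thus $G(n)\ge(0.384-o(1))\log k$, contradicting (4). ∎

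## 4. Zero temperature

The single-wall assertion below is due to Newman and Stein [11] for their metastates. We give a short proof for general pairs.

**Lemma 8.** For any pair, $P=F+F'$ is almost surely empty or a single bi-infinite path. Orient it by a fair coin and mark it by the partial sums of $w$. This marked line satisfies (A) and (B).

*Proof.* All degrees in $P$ are even, and $w'=-w$ on $P$. By (G1), a cycle in $P$ would have weight zero, which has probability zero. By the bound on ends, each component of $P$ is therefore a bi-infinite path. Call these paths walls, orient them independently, and mark them by partial sums $h$ of $w$.

Root at a vertex $u_0$ of a wall $P_1$, and let $e=u_0u_1$. Resample $a_e$ conditionally on $s_e$, on the data in the covariance property, and on whether $e$ belongs to $F$ and to $F'$. Call this *wall resampling*. The old and new samples are exchangeable. By (G2), $F$ and $F'$ are unchanged, while $w_e$ changes almost surely.

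Wall resampling adds a nonzero constant to $h_i$ for $i>0$ and leaves $h_i$ unchanged for $i\le0$. Lemma 6, applied before and after, gives $\mathcal L=0$.

Next, a region between walls has at most two boundary walls. Otherwise a finite tree joining three of them would cut the region into three unbounded parts. The corresponding cluster of primal edges not crossed by walls would then have three ends.

So if there are several walls, then with positive probability the region to the left of $P_1$ has exactly one other boundary wall $P_2$. Let $u_i'$ be a nearest vertex of $P_2$ to $u_i$. Let $r_i$ be the $a$-weight of a shortest lattice path between them. Make both choices by a translation-covariant geometric rule.

The two sequences $H_i^\pm=h(u_i)\pm h(u_i')$ have stationary increments. Wall resampling gives $\mathcal L=0$ for each of them. Now add $P_1[u_0,u_i]$, $P_2[u_0',u_i']$ and the two connecting paths. The resulting set has empty boundary, so (G1) for both states gives
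$$\min_\pm|H_i^\pm-H_0^\pm|\le r_0+r_i.$$
Since $(r_i)$ is stationary and finite, one of the two sequences has $\mathcal L\ne0$. This contradiction shows that there is at most one wall.

Finally, $d(uv)\le w(P[u,v])\le-d'(uv)$, so (A) follows from Lemma 3. ∎

**Proposition 9.** In every zero-temperature metastate, $F$ is a function of $J$.

*Proof.* Suppose not, and take two conditionally independent copies. By ergodicity, $\mathbb P(P\ne\varnothing\mid J)$ is a constant $p_0>0$. Write $u<v$ if both vertices lie on $P$ in this order. For $u,v\in P$, define the *excess*
$$\xi(u,v)=w(P[u,v])-d(uv)\ge0.$$
In this proof, the constants $M$ and $c_0>0$ may change between steps.

**Step 1: bounded excess at large distances.** Fix $u,v$ and reverse the signs on a path between them. Tildes denote the new objects. We claim that $P$ and $\tilde P$ are both nonempty with probability at least $p_0^2/6$.

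To see this, take four conditionally independent copies. With probability $p_0^2$, the first two differ before the reversal and the last two differ after it. On this event, one of the six pairs differs both before and after.

Let $r(u)$ be the $a$-weight of a shortest lattice path from $u$ to $P$, ending at $u'$. By (G1), $(d+d')(uv)\le2r(u)+2r(v)$. The reversal negates the left side. When both walls are present, this gives
$$\xi(u',v')\le-(d+d')(u'v')\le2\big(r(u)+r(v)+\tilde r(u)+\tilde r(v)\big).$$
These weights and the distances to the walls are tight by stationarity. So, for $Z_n$ uniform in $B_n$ and some $M$,
$$\liminf_n\mathbb P\big(0<Z_n,\ \xi(0,Z_n)\le M\big)>0. \tag{5}$$

Let $\omega$ denote the oriented pair, and set $\xi(u,v)=\infty$ unless $u<v$. Along one subsequence, take limits $\xi^+(v)$ of $\xi(v,Z_n)$ and $\xi^-(v)$ of $\xi(Z_n,v)$, jointly with $\omega$. These are stationary fields. By (G1), each is finite either at all vertices of $P$ or at none.

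The conditional probabilities $\pi^\pm(\omega)$ of finiteness are translation invariant. Translating by $-Z_n$ shows that $\mathbb E[\chi\pi^+;0\in P]=\mathbb E[\chi\pi^-;0\in P]$ for every bounded invariant $\chi$. Hence $\pi^+=\pi^-$, and (5) gives $\mathbb E[\pi^+\pi^-;0\in P]>0$.

Also, $\mathbb P(M\le\xi^+(v)<\infty)$ does not depend on $v$ and tends to zero as $M\to\infty$. Take $x$ uniform in $B_m$ and, independently, $y$ uniform in $B_{n(m)}$, with $n(m)$ sufficiently large. Along a subsequence of $m$ we obtain
$$\mathbb P\big(x<0<y,\ \ \xi(x,0),\,\xi(0,y),\,\xi(x,y)\le M\big)\ge c_0. \tag{6}$$
The law of $(x,y)$ is asymptotically translation invariant.

**Step 2: the optimal path from $x$ to $y$ has positive density.** Put
$$Q=F+F^{xy},\qquad A(v)=d(xy)-d(xv)-d(vy).$$
We claim that, for large $m$ in the subsequence,
$$\mathbb P\big(0\in Q,\ A(0)<M\big)\ge c_0. \tag{7}$$

Condition on $0\in P$, and define
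$$\Phi_m(\omega)=\mathbb E_{x,y}\big[\arctan\xi(x,y);\ x<0<y\big].$$
These functions are asymptotically invariant under moving the root along $P$. Let $\bar\Phi_m$ be their ergodic averages along $P$. Obtain $\hat\omega$ by wall resampling at $e=u_0u_1$, and let $\mathcal D$ be the event that $w_e$ decreases.

On $\mathcal D$, (G2) shows that the excess of a segment containing $e$ cannot increase, and that the excess of any other segment cannot decrease. The first fact gives $\Phi_m(\hat\omega)\le\Phi_m(\omega)$. For fixed $m$, the segments containing $e$ make no contribution to the ergodic average, so the second fact gives $\bar\Phi_m(\hat\omega)\ge\bar\Phi_m(\omega)$.

Apply Lemma 5 with $\psi=\mathbb P(\mathcal D|\omega)$ and with $\psi=\mathbb P(\mathcal D|\hat\omega)$. Together with these two inequalities, it yields
$$\mathbb E\big[\Phi_m(\omega)-\Phi_m(\hat\omega);\ \mathcal D\big]\to0.$$

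We have $\mathbb P(\mathcal D|\omega)>0$ almost surely. So the intersection of $\mathcal D$ with the event in (6) has probability bounded below. On this intersection, the change in $\xi(x,y)$ tends to zero in probability. Therefore $d(xy)$ decreases, except on an event of vanishing probability. By (G2), this means that $e\in Q$ in $\hat\omega$.

Before resampling, $A(0)=\xi(x,0)+\xi(0,y)-\xi(x,y)$ is bounded on the event in (6). Resampling changes it by a tight amount. Since $\hat\omega$ has the same law as $\omega$, this proves (7).

**Step 3: a new pair.** For each $m$, approximate the first metastate by a system of sufficiently large order. We may arrange that its unperturbed box contains all possible $x,y$, and that (7) persists. In this finite system, uniqueness of minimizers makes $Q$ a simple path from $x$ to $y$. Define
$$\phi(v)=d(xv)-d(vy).$$
For $v\in Q$, we have $d(xv)\le w(Q[x,v])$ and $d(vy)\le w(Q[v,y])$. The slacks in these inequalities sum to $A(v)$. Thus
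$$|2w(Q[x,v])-d(xy)-\phi(v)|\le A(v). \tag{8}$$

Take a joint subsequential limit of the states for $T$ and $T+xy$, the extended-real field $A$, and the increments of $\phi$. It is translation invariant. The two states form a pair, because $T+xy$ is obtained by reversing signs far from the origin. By Lemma 8, the limit of $Q$ is a marked line satisfying (A) and (B). By (7) and (G1), with positive probability it is nonempty and $A$ is finite on it.

On this event, $\phi$ cannot be constant along the line. Otherwise (8) would give $2|h_i|\le A(u_0)+A(u_i)$, contradicting (B). Consequently there are a directed edge $e=(p,q)$ and constants $\delta,M>0$ such that, along a subsequence and with probability bounded below,
$$Q\text{ crosses }e\text{ from }p\text{ to }q,\qquad a_e\le M,\qquad|\phi(p)-\phi(q)|>\delta. \tag{9}$$

**Step 4: an exact reversal.** On the event (9), write $Q=Q^-\cup\{e\}\cup Q^+$, with $Q^-$ running from $x$ to $p$. Let $g(S)$ be the minimum of $w(\gamma)$ over sets $\gamma$ with $e\notin\gamma$ and $\partial\gamma=S$. Consider
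$$\begin{aligned}S_1&=g(\varnothing)+g(xypq),& S_2&=g(xp)+g(qy),\\ S_3&=g(xq)+g(py),& S_4&=g(xy)+g(pq).\end{aligned}$$

The smallest of these four numbers is attained at least twice. Indeed, the sum of the two minimizers for any one of them contains a path from $x$ to one of $y,p,q$. Adding this path to both minimizers preserves their total weight and gives competitors for another of the four numbers.

Optimality of $F$ and $Q$ gives $g(\varnothing)=0$, $g(pq)>-w_e$ and $g(xy)>w(Q)$. Therefore
$$S_2\le w(Q^-)+w(Q^+)=S_1<S_4.$$

Put $\alpha=g(xq)-g(xp)$ and $\alpha'=g(yq)-g(yp)$. Splitting according to whether $e$ is used,
$$d(xq)-d(xp)=\min(\alpha,w_e)-\min(0,\alpha+w_e).$$
This equals $\operatorname{sgn}(w_e)$ times the truncation of $\alpha$ to $[-a_e,a_e]$. The same formula holds with $y$ and $\alpha'$. By (9), the two truncations differ by more than $\delta$, so $S_3-S_2=\alpha-\alpha'\ne0$.

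It follows that $S_1=S_2<S_3$. In particular, $Q^-$ and $Q^+$ are the minimizers defining $g(xp)$ and $g(qy)$.

If $w_e$ is replaced by any $t\in(-\alpha,-\alpha')$, the minimum-weight sets with boundaries $xp$ and $py$ are therefore $Q^-$ and $Q^+\cup\{e\}$. This interval meets $[-a_e,a_e]$ in an interval of length greater than $\delta$. The support of $\nu$ is an interval and $a_e\le M$, so its $\nu$-measure is bounded below.

Now reverse the signs on a fixed path from $x$ to $p$ that avoids $e$, and resample $J_e$ independently. This preserves the law of the system. The new weight $t$ of $e$ in the old spin configuration has law $\nu$. With probability bounded below, (9) holds and $t\in(-\alpha,-\alpha')$.

On this event, the new minimizers are $F^\circ+Q^-$ and $F^\circ+Q^++\{e\}$, where $F^\circ$ agrees with $F$ off $e$. So the path $Q$ is unchanged, while $w$ is negated on $Q^-$ and unchanged on $Q^+$.

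Pass to a joint limit of the old and new systems. Condition on this event and on the orientation from $p$ to $q$, and root at $q$. This gives (C), contradicting Proposition 7. ∎

## 5. Positive temperature

Fix a pair $\Gamma=(J,\mu,\mu')$. Sample $F$ and $F'$ independently from its two states, and let $D=F+F'$. Put $\kappa_e=e^{-2\beta a_e}$. The set $\Omega$ of *open* edges is the union of $F\cup F'$ with an independent percolation of parameters $\kappa_e^2$.

This is a double random current on the dual lattice, with sources $T$. Its use together with the Burton–Keane argument follows Raoufi's treatment of ferromagnets [14].

Let $\mathcal T$ be the tail $\sigma$-field of $(F,F',\Omega)$ with $\Gamma$ known. Translation-invariant variables are $\mathcal T$-measurable up to null sets, as one sees by translating local approximations.

**Proposition 10.** For every local $O$, $\ \mathbb E[O(\eta)-O(\eta')\mid\mathcal T]=0$.

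*Proof.* The Gibbs property and covariance give *finite energy*. That is, we may resample finitely many couplings and modify $(F,F',\Omega)$ on finitely many edges, and the resulting law is absolutely continuous, provided that
$$\partial F=\partial F'=T,\qquad F\cup F'\cup\{e:a_e=0\}\subset\Omega.$$
In particular, $\Omega$ has at most one infinite cluster, and this cluster has at most two ends.

An open edge has weight $\kappa_e$ if it lies in $D$. It has weight $\kappa_e^2$ if it lies in both $F$ and $F'$, or in neither. This gives two *switching* rules.

- **(S1)** Adding a finite open set with empty boundary to both $F$ and $F'$ preserves weights.
- **(S2)** Let $\tilde\Gamma$ be obtained by reversing the signs on $\gamma$, and put $X=\ell+\ell'$. On $\{\gamma\subset\Omega\}$, the law of $(\eta,\eta',\Omega)$ given $\Gamma$ is $e^{X(\partial\gamma)}$ times its law given $\tilde\Gamma$.

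**Step 1: reduction to a wall.** Let $\mathcal E$ be the event that some finite cut splits the infinite cluster into two infinite connected parts and contains an odd number of edges of $D$. Since $\partial D=\varnothing$, all cuts that split the cluster in this way have the same parity.

Suppose $\mathcal E$ fails, and let $\Lambda$ be the support of $O$. Every component of $\Omega\setminus\Lambda$ then contains an even number of points of $\partial(D\cap\Lambda)$. So there is a finite $C\subset\Omega$ with $\partial C=\varnothing$ and $C\cap\Lambda=D\cap\Lambda$. Choose $C$ as a function of $(\Omega,D)$. Switching along it interchanges $F$ and $F'$ on $\Lambda$. By (S1), the proposition holds on $\mathcal E^c$.

Assume now that $\mathbb P(\mathcal E)>0$. On $\mathcal E$, a *bridge* is a single edge that separates the two ends. It necessarily lies in $D$.

Bridges exist almost surely on $\mathcal E$. Take a cut as above and fix one of its edges. By adding open cycles to $F$ and $F'$ separately, remove the other cut edges from both. Give those edges nonzero couplings and close them. The modified sample has a bridge. By finite energy and stationarity it has infinitely many, and all but finitely many of these are bridges of the original sample. By mass transport, the bridges form a two-sided sequence of positive density.

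**Step 2: $X$ is tight.** Let $\mathcal A=\{\mathbb P(\mathcal E|\Gamma)>0\}$. By finite energy, this event is preserved by finite sign reversals. We claim that
$$\sup_{u,v}\mathbb P\big(\mathcal A,\ |X(uv)|>M\big)\to0\qquad(M\to\infty). \tag{10}$$

Apply (S2) to the first open path from $u$ to $v$ in a fixed enumeration, and sum over this path. The law of $\Omega$ given $\tilde\Gamma$ depends only on the endpoints of the path. Hence
$$\mathbb P(u\leftrightarrow v\mid\Gamma)\le e^{X(uv)}.$$

The left side is at least the product of two factors. The first is the conditional probability that the boxes of radius $R$ around $u$ and $v$ both meet the infinite cluster. The second is $\prod\kappa_e^2$ over these boxes. Take $R$ large and use stationarity. This shows that $X(uv)$ is tight from below on $\mathcal A$.

A sign reversal from $u$ to $v$ preserves the law, preserves $\mathcal A$, and negates $X(uv)$. This proves (10).

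**Step 3: marking the bridges.** Independently of the sample, choose uniform vertices $o,x$ in $B_n$ and a uniform directed edge $f=(y,y')$ in $B_n$. Choose $N=N(n)$ so large that, with probability $1-o(1)$, $B_N$ contains every finite cluster meeting $B_{2n}$ and every piece of the infinite cluster between two bridges in $B_{2n}$.

For a directed edge $e=(p,q)$ other than $f$, define:

- $K_e$, the set of vertices that lie outside $B_N$ or are connected to the outside in $\Omega\setminus\{e,f\}$;
- $R_e$, the set of edges with no endpoint in $K_e$;
- $\mathcal G_e$, the $\sigma$-field generated by $\Gamma,o,x,f$ and the sample off $R_e$.

Call $e$ *admissible* if $p,y'\in K_e$, $q,y\notin K_e$ and $e,f\in D$. In that case, given $\mathcal G_e$, the restrictions of $F$ and $F'$ to $R_e$ are independent Gibbs samples. Their prescribed boundaries $S$ and $S'$ satisfy $S'=S+qy$. In particular, $q$ and $y$ are connected in $D\cap R_e$. Put
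$$H(e)=\log\frac{Z_{R_e}(S')}{Z_{R_e}(S)},\qquad Z_R(S)=\sum_{C\subset R,\ \partial C=S}\ \prod_{e'\in C}\kappa_{e'}.$$

Replace $T$ by $T+qy$ in the first replica only. This multiplies the probability of admissible exploration data by $e^{H(e)-\ell(qy)}$. Total probability is at most one, and the same argument applies to the second replica. Hence
$$\mathbb E\big[e^{H(e)-\ell(qy)};\ e\text{ admissible}\big]\le1,\qquad \mathbb E\big[e^{-H(e)-\ell'(qy)};\ e\text{ admissible}\big]\le1.$$
Together with (10), these bounds show that, uniformly in $e,f,N$,
$$H(e)-\ell(qy)\text{ is tight on }\mathcal E\cap\{e\text{ admissible}\}. \tag{11}$$

Call an admissible edge $e$ *selected* if $e$ and $f$ are bridges and $x$ lies in the component of $p$ in $\Omega\setminus\{e\}$. This event belongs to $\mathcal G_e$. The selected bridges form an interval in the sequence of bridges and are directed towards $f$. Mark their heads by $H$.

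Centre at $o$ and take a subsequential local limit, jointly with the sample. Differences of marks are tight by (11). The probability that an end of the interval is near $o$ tends to zero. The limit is therefore a marked line that contains the heads of either all the bridges or none.

Let $\pi$ be the conditional probability, given the sample, that this line is nonempty. It is translation invariant. It is also positive almost surely on $\mathcal E$. Indeed, on any invariant subevent of $\mathcal E$, bridges have positive density, and each ordered triple of bridges in $B_n$ gives a successful choice of $(x,o,f)$.

The variable $\ell(uy)-\ell(vy)$ has the same law as $\ell(uv)$. So (11) and Lemma 3 give (A).

**Step 4: reversing half the line.** Before taking the limit, suppose $o=u_0$ is the head of a selected bridge. Let $u_i$ and $H_i$ be the successive heads and marks. Write $U\approx V$ if
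$$\lim_{M\to\infty}\sup_i\limsup_n\mathbb P\big(o\text{ is such a head},\ |U-V|>M\big)=0.$$
Moving the root a fixed number of steps asymptotically preserves the law. Thus (11) gives $H_i\approx\ell(u_iy)$.

Reverse the signs on the first simple open path from $x$ to $o$, keeping $\eta,\eta',\Omega$ fixed. By (S2), the image of the law restricted to $\{X(xo)\le M\}$ is at most $e^M$ times the original law. By (10), the new law is therefore absolutely continuous, uniformly in $n$.

The selected bridges do not change. For $i\ge0$, the path avoids the region defining $H_i$, so $\tilde H_i=H_i$. For every $i$,
$$\tilde H_i\approx\tilde\ell(u_iy)=\ell(xu_0u_iy)-\ell(xu_0).$$
Consequently,
$$\ell(xu_0u_iy)\approx\ell(xu_0)+\ell(u_iy)\qquad(i\ge0). \tag{12}$$

Taking $i=0$ in (12) and moving the root gives $\ell(xy)\approx\ell(xu_i)+\ell(u_iy)$ for every $i$. For $i<0$, apply (12) with the root at $u_i$. We obtain
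$$\tilde H_i\approx\ell(xu_i)+\ell(u_0y)-\ell(xu_0)\approx2\ell(u_0y)-\ell(u_iy)\approx2H_0-H_i.$$

In the limit this is a coupling as in (C), with first marginal $\mathbf P$. It preserves the invariant event $\{\mathcal L=0\}$, because the forward marks agree. Apply Proposition 7 to the line restricted to that event. It gives
$$\mathcal L\ne0\quad\text{almost surely whenever the line is nonempty}. \tag{13}$$

**Step 5: the replicas agree.** Let $M_e$ and $M_e'$ be the conditional laws of $\eta$ and $\eta'$, seen from $o$, given $\mathcal G_e$.

Admissible edges are pivotal for the connection of $y$ to the outside in $\Omega\setminus\{f\}$. Order them from the outside inwards. The sets $K_e$ increase in this order, and $\mathcal G_e$ determines all earlier admissible edges and their data. Thus the conditional laws form martingales, if we reveal everything after the last admissible edge.

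Include these laws in the joint limit. By Doob's upcrossing inequality, $M_e$ and $M_e'$ converge to limits $M_{-\infty}$ and $M'_{-\infty}$ as $e$ moves backwards along the line. We show that these limits are equal.

Fix a box of edges $\Lambda$ around $o$, and work on the event that it meets the infinite cluster. Consider two modifications:

1. Open every edge of $\Lambda$.
2. Open every edge of $\Lambda$, and resample $J_\Lambda$ as $\hat J_\Lambda$, keeping $\eta,\eta'$ fixed.

Both are absolutely continuous, uniformly in $n$. Include their marked lines in the joint limit, with the same additive normalization. Lemma 6 then applies to both.

The two modifications give identical marks to all sufficiently late bridges. For sufficiently early bridges $e$, we have $\Lambda\subset R_e$. The first modification leaves $H(e)$ unchanged, and the second adds
$$\log M_e'\big(e^{\beta(\hat J-J)\cdot\eta}\big)-\log M_e\big(e^{\beta(\hat J-J)\cdot\eta}\big).$$
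This quantity converges as $e$ moves backwards. By Lemma 6, $\mathcal L$ is invariant under translation by its limit. By (13), the limit is zero.

This holds for almost every $\hat J_\Lambda$. The support of $\nu$ has at least two points, so the corresponding exponentials span all functions of $\eta_\Lambda$. Letting $\Lambda$ grow gives $M_{-\infty}=M'_{-\infty}$.

Finally, let $e(r)$ be the first selected bridge within distance $r$ of $o$. The event $\{e(r)=e\}$ belongs to $\mathcal G_e$. Every bounded $\mathcal T$-measurable $\chi$ is $\mathcal G_e$-measurable. Hence
$$\mathbb E\big[\chi\,(O(\eta)-O(\eta'));\ e(r)\text{ exists}\big]=\mathbb E\big[\chi\,(M_{e(r)}(O)-M'_{e(r)}(O));\ e(r)\text{ exists}\big].$$

Let $n\to\infty$. The marginal law of the sample does not depend on $n$, so we may pass to the limit even though $\chi$ is only measurable. Then let $r\to\infty$, which sends $e(r)$ backwards along the line. We obtain
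$$\mathbb E\big[\chi\pi\,(O(\eta)-O(\eta'))\big]=0.$$
Since $\pi$ is $\mathcal T$-measurable and positive on $\mathcal E$, the proposition follows. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Metastates exist by Lemma 4.

At $\beta=\infty$, apply Proposition 9 to a mixture of any two metastates. It shows that all metastates give the same ground state. Let $\mu_J$ be the point mass at this state.

At $\beta<\infty$, apply Proposition 10 to two conditionally independent metastates. It gives $\mu=\mu'$. So all metastates equal one function $\mu_J$ of $J$. Testing against tail functions of $\eta$ alone shows also that $\mu_J$ is tail trivial. It does not depend on the auxiliary signs of zero couplings, because the metastate of Lemma 4 with $G=0$ does not.

Apply Lemma 4 to $G$ and to $-G$. It shows that every invariant Gibbs law has conditional law $\mu_J$. At $\beta=\infty$, single-edge observables suffice here, since their conditional means are $\pm1$.

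A random Gibbs measure $\mu$ whose joint law with $J$ is invariant therefore has conditional mean $\mu_J$. Since $\mu_J$ is extremal,
$$\mu=\mu_J\quad\text{almost surely}. \tag{14}$$

Now choose a maximizing boundary condition in (1), and translate the resulting measure by a uniform point of $B_L$. Every subsequential limit is an invariant random Gibbs measure. By (14), the expectation of the expression in (1) tends to zero. The passage to the limit is valid for the measurable function $\mu_J(O)$, because the marginal law of $J$ is fixed.

For almost sure convergence, tile $B_L$ by translates of $B_l$. By the Gibbs property and convexity, the unnormalized maximum in (1) is at most the sum of the corresponding maxima over the tiles, plus $O(lL)$. Apply the ergodic theorem and let $l\to\infty$. ∎

*Proof of Corollary 2.*

1. Every Gibbs state is a mixture of the measures $\langle\cdot\rangle_L^\tau$, so this follows from (1).

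2. The first assertion is (14). By extremality, almost every pure component $\alpha$ of the spin measure has bond law $\mu_J$. So the average of $\alpha$ and its flip is the same for all these components. Distinct pure states are mutually singular, so only one flip-related pair occurs.

3. Every subsequential limit of the periodic states is invariant. Apply (14).

4. Part 3 also holds for antiperiodic conditions with the seam far from the origin, since moving the seam is a gauge transformation. Let $K_L$ be the free energy difference. Reversing the $L$ signs on a seam negates $K_L$. The Efron–Stein inequality therefore gives
$$\mathbb EK_L^2\le CL\,\mathbb E(\nabla_eK_L)^2,$$
where $\nabla_e$ is the change caused by reversing one of these signs. We have $|\nabla_eK_L|\le4a_e$, so it suffices to show that $\nabla_eK_L\to0$ in probability.

   For $\beta<\infty$, this follows from the convergence of $\langle e^{-2\beta J_e\eta_e}\rangle$ to the same limit in both systems. For $\beta=\infty$, the values of $J_e$ at which the two ground states disagree on $e$ form an interval. Its $\nu$-measure tends to zero in probability. Since the support of $\nu$ is an interval, so does the length of its intersection with $[-a_e,a_e]$. That length equals $|\nabla_eK_L|/2$. ∎
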